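\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\lineinfty}{\PP^1_\infty}
\newcommand{\zoladek}{\.Zo\l\c adek}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\divg}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

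\begin{document}

\title[Algebraic unfoldings of cubic centers]{Algebraic Unfoldings and the Poincar\'e Center Problem in Degree 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all cubic centers have the same algebraic origin: they are the points where a family of planes touches an algebraic foliation of a threefold. No genericity assumption is needed. As a consequence, the Cerveau--Lins Neto conjecture on codimension one foliations implies that every real cubic center is transversely projective or reversible. We prove this alternative unconditionally for systems that have a star node or a singular point with zero linear part.
\end{abstract}

\maketitle

\section{Introduction}

Consider a real or complex polynomial vector field
\begin{equation}\label{eSystem}
 v=P\partial_x+Q\partial_y,\qquad P=-y+\dots,\quad Q=x+\dots,
\end{equation}
where the dots stand for terms of degree $2,\dots,d$, and put $\omega=P\,dy-Q\,dx$. The origin is a {\sl center} if $v$ has an analytic first integral $x^2+y^2+\dots$. By Poincar\'e and Lyapunov this is equivalent to the vanishing of an infinite sequence of polynomials $s_1,s_2,\dots$ in the coefficients of $v$, the {\sl focal values}. Their common zero set is the {\sl center variety}. The center problem asks for the reasons that can make all $s_j$ vanish.

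For $d=2$ there is only one reason. Dulac \cite{Dulac} showed that every quadratic center is Darboux integrable. For $d=3$ there is at least one more, reversibility, and \zoladek{} conjectured that the two together account for all cubic centers \cite{Zol1,Zol2}. He also gave long lists of examples. Experiments over finite fields predict more than a hundred further components of the cubic center variety, and von Bothmer \cite{vB} recently constructed several of them from singular curve configurations. Logarithmic and pull-back families are known to give components in arbitrary degree \cite{Mov,Zare,GM}. All these results start from a mechanism and produce centers.

In this paper we start from an arbitrary cubic center and produce a mechanism. Write $v=v_1+v_2+v_3$ for the decomposition into homogeneous parts. We call $v$ {\sl properly cubic} if $P$ and $Q$ are coprime and $v_3$ is not a multiple of $x\partial_x+y\partial_y$. The remaining systems define foliations of $\PP^2$ of degree at most $2$, and their centers are Darboux integrable \cite{Dulac,CLN}.

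\begin{defn}
An {\sl algebraic unfolding} of $v$ consists of a smooth affine algebraic curve $\Lambda$ with an \'etale coordinate $t$, a point $t_0\in\Lambda$, and a regular $1$-form
\[
 \Omega=P_t\,dy-Q_t\,dx-h_t\,dt
\]
on $\CC^2\times\Lambda$ such that $\Omega\wedge d\Omega=0$ and $(P_{t_0},Q_{t_0})=(P,Q)$. We require $\deg P_t,\deg Q_t\le3$ and $\deg h_t\le4$ in $x,y$.
\end{defn}

\begin{thm}\label{tMain}
A properly cubic system \eqref{eSystem} has a center at the origin if and only if it has an algebraic unfolding with $h_{t_0}(0,0)\neq0$. If $v$ is real, the unfolding can be chosen real.
\end{thm}

So the algebraic foliation $\sG=\{\Omega=0\}$ of the threefold $\PP^2\times\Lambda$ is regular at the center, and the center is a point where the plane $t=t_0$ touches a leaf. The difficult part of the theorem is that $\Lambda$ is algebraic.

Foliations of threefolds are expected to be much more rigid than foliations of the plane. The conjecture of Cerveau and Lins Neto, which goes back to Brunella, says that a codimension one foliation of a projective manifold is transversely projective or the rational pull-back of a foliation of a surface, see \cite{CLLPT}. Theorem \ref{tMain} turns the question of \zoladek{} into a case of this conjecture. The terms in the next statement are defined in Section \ref{sZoladek}.

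\begin{thm}\label{tZoladek}
Let $v$ be a real cubic system \eqref{eSystem} with a center. Assume one of the following:
\begin{enumerate}
\item the Cerveau--Lins Neto conjecture holds on products of $\PP^2$ with a curve;
\item the foliation defined by $v$ has a singular point in $\PP^2_\CC$ whose linear part is a scalar matrix, possibly zero.
\end{enumerate}
Then $v$ is transversely projective, or it is reversible with a straight line as axis.
\end{thm}

We do not prove \zoladek's conjecture in full, and we do not list the components of the center variety. Remark \ref{rGap} says what is missing.

The proof of Theorem \ref{tMain} has three parts. In Section \ref{sFlow} we write down a polynomial vector field $D$ on the center variety whose trajectories are analytic unfoldings. The task is then to show that the whole Zariski closure of a trajectory is an unfolding.

In Section \ref{sCharP} we reduce modulo $p$. A cubic system in characteristic $p$ has the inverse integrating factor $v\wedge v^p$, of degree at most $2p+4$. We show that if it is nonzero, a center in characteristic $0$ forces the existence of one of degree at most $p+4$. This is exactly the gain needed to prove that the directions of unfolding are closed under $p$-th powers.

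It is an open conjecture that closedness under $p$-th powers implies algebraicity. Section \ref{sArithmetic} collects the known cases that we need. In Section \ref{sInfinity} we reduce our problem to these cases by working order by order along the line at infinity. This is possible because a cubic system has only four singular points there. Theorem \ref{tZoladek} is proved in Section \ref{sZoladek}.

Several of our tools come from foliation theory. Unfoldings were studied by Suwa \cite{Suwa}, and the distribution of unfolding directions in a family is Genzmer's Schlesinger foliation \cite{Genzmer}. The integrating factor in characteristic $p$ is used in \cite{CLLPT}, and its divisor is studied in \cite{MP}. Order by order arguments with twisted cohomology along an invariant divisor appear in \cite{CLPT}. Liu \cite{Liu1,Liu2} applies known cases of the Grothendieck--Katz conjecture to $p$-closed foliations of codimension one.

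\section{Preliminaries}\label{sPrelim}

Let $v$ be a cubic vector field with coefficients in a field $K$. We write $\xi\wedge\zeta$ for the determinant of two plane vector fields, so that $\omega(\zeta)=v\wedge\zeta$. We put $E=x\partial_x+y\partial_y$ and
\[
 L(h)=v(h)-h\divg v .
\]
The nonzero solutions of $L(h)=0$ are the {\sl inverse integrating factors}. Since $L$ is the Lie derivative on bivectors, we have
\begin{equation}\label{eLie}
 L(\xi\wedge\zeta)=[v,\xi]\wedge\zeta+\xi\wedge[v,\zeta].
\end{equation}

A derivation $\partial$ of $K$ acts on polynomials and vector fields through their coefficients. Put $C_\partial=v\wedge\partial v$. This is a polynomial of degree at most $6$.

\begin{defn}
A derivation $W=\partial+\zeta$, with $\zeta$ a rational or formal plane vector field, is a {\sl lift} of $\partial$ if $[W,v]$ is a multiple of $v$. We call $\partial$ an {\sl unfolding direction} if
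\begin{equation}\label{eUnfold}
 L(h)=C_\partial
\end{equation}
has a solution $h\in K[x,y]$ of degree at most $4$.
\end{defn}

By \eqref{eLie}, $\partial+\zeta$ is a lift if and only if $h=v\wedge\zeta$ solves \eqref{eUnfold}. Brackets of lifts are lifts. In characteristic $p$ so are $p$-th powers, because $[W^p,v]=(\operatorname{ad}W)^pv$. For a family $\omega_t$, the form $\omega_t-h\,dt$ is integrable if and only if \eqref{eUnfold} holds with $\partial=\partial_t$.

One direction of Theorem \ref{tMain} is immediate.

\begin{lem}\label{lEasy}
If $v$ has an unfolding with $h_{t_0}(0,0)\ne0$, then the origin is a center.
\end{lem}

\begin{proof}
By Frobenius' theorem $\Omega$ is locally a unit times $dH$. The restriction of $H$ to $t=t_0$ is a first integral of $v$ with a nondegenerate critical point.
\end{proof}

\begin{example}
If $V$ is an inverse integrating factor of degree at most $4$ with $V(0,0)\neq0$, then $\omega-V\,dt$ is such an unfolding. If $\omega=a(x,y^2)\,y\,dy-b(x,y^2)\,dx$ is symmetric in the $x$-axis, one can take
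\[
 \Omega=a(x,y^2+2t)(y\,dy+dt)-b(x,y^2+2t)\,dx .
\]
\end{example}

The bound $4$ has a geometric meaning. Let $T$ be the bundle of vector fields on $\PP^2$ that are tangent to the line at infinity $\lineinfty$, and identify $\sO(n)$ with $\sO(n\lineinfty)$. A properly cubic $v$ is a section of $T(2)$ with a finite zero set $Z$. On $\PP^2\setminus Z$ we have an exact sequence
\begin{equation}\label{eSequence}
 0\to\sO(-2)\xrightarrow{\ v\ }T\xrightarrow{\ v\wedge\ }\sO(4)\to0,
\end{equation}
and $L$ is a differential operator $\sO(4)\to\sO(6)$ on all of $\PP^2$.

\section{A Vector Field on the Center Variety}\label{sFlow}

Let $\CC^{14}$ be the space of cubic systems \eqref{eSystem}, $I=(s_1,s_2,\dots)$ the ideal of focal values and $M$ its zero set.

\begin{prop}\label{pD}
There are a polynomial vector field $D$ on $\CC^{14}$ and a polynomial $h_D$ on $\CC^2\times\CC^{14}$, of degree at most $4$ in $x,y$, such that
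\[
 D(I)\subset I,\qquad h_D(0,0)=1,\qquad L(h_D)=C_D\ \text{ on } M.
\]
Both have rational coefficients. Near every point of $\PP^2$ other than the origin, $h_D=v\wedge\zeta$ for a local section $\zeta$ of $T$.
\end{prop}

\begin{proof}
Write $v=x\xi_1+y\xi_2$ with $\deg\xi_i\le2$ and put $h_0=\xi_1\wedge\xi_2$. Then $h_0(0,0)=1$ and
\begin{equation}\label{eBezout}
 h_0=v\wedge\frac{\xi_2}{x}=-v\wedge\frac{\xi_1}{y}.
\end{equation}
As $v_1$ has trace zero, $\xi_1(x)+\xi_2(y)=ax+by$ with $\deg a,\deg b\le1$. Now \eqref{eLie} gives
\[
 L(h_0)=v\wedge[\xi_1,\xi_2]-(ax+by)h_0=v\wedge\eta_0,\qquad \eta_0=[\xi_1,\xi_2]-a\xi_2+b\xi_1 .
\]
Notice that $\deg\eta_0\le3$. Choose an affine vector field $\zeta_0$ and a constant $c$, depending linearly on $\eta_0$, such that
\[
 \eta:=\eta_0+[v,\zeta_0]+cv=\gamma E+(\text{terms of degree $2$ and $3$})
\]
with a constant $\gamma$. Define $Dv=\eta-\gamma E$ and $h_D=h_0+v\wedge\zeta_0$. Then $L(h_D)=v\wedge\eta$, and the last claim follows from \eqref{eBezout}.

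Over the ring $\CC[\CC^{14}]/I$ there is a formal first integral $H=x^2+y^2+\dots$, and $\omega=V\,dH$ for a unit $V$. We have $L(h_D)=V\,v(h_D/V)$ and $v\wedge\eta=V\eta(H)$. With $\varepsilon^2=0$ this says
\[
 (v+\varepsilon\eta)(H-\varepsilon h_D/V)=0 .
\]
Since $x^2+y^2$ is not in the image of $v_1$, the quadratic terms give $\gamma\in I$. Hence $v+\varepsilon Dv$ has a first integral whose quadratic part is a unit times $x^2+y^2$. Its focal values $s_j+\varepsilon Ds_j$ therefore vanish modulo $I$.
\end{proof}

From now until the end of Section \ref{sInfinity} we fix a properly cubic $v^0\in M$ at which $D$ does not vanish. Let $M_0\subset M$ be the Zariski closure of the trajectory of $D$ through $v^0$. It is irreducible. Let $K$ be its function field and $v$ the generic member of $M_0$, a properly cubic system over $K$. We write $\Der K$ for the derivations over $\CC$ and
\[
 U\subset\Der K
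\]
for the $K$-subspace of unfolding directions. We have $D\in U$. Because the trajectory is Zariski dense,
\begin{equation}\label{eConstants}
 \{a\in K: Da=0\}=\CC .
\end{equation}
This remains true in finite extensions of $K$, to which we pass freely. Our goal is to prove $U=\Der K$.

We first solve \eqref{eUnfold} locally at infinity. Put $f=v\wedge E$. Its leading form $f_4$ is not zero. Let $\Sigma\subset\lineinfty$ be the set of zeros of $f_4$, which we may assume to be defined over $K$. Let $\sO_q$ be the completed local ring of $\PP^2_K$ at $q\in\Sigma$. Exchanging $x$ and $y$ if necessary, $\sO_q=K[[s-s_q,z]]$ with $s=y/x$ and $z=1/x$.

\begin{lem}\label{lLocal}
For every $\partial\in\Der K$ and $q\in\Sigma$, equation \eqref{eUnfold} has a solution in $z^{-4}\sO_q$.
\end{lem}

\begin{proof}
The germ $\tilde v=z^2v$ has an isolated zero at $q$. By Proposition \ref{pD}, $D$ has a lift $W$ that preserves $\sO_q$ and the ideal $(z)$, and $[W,\tilde v]\in\sO_q\tilde v$. So $W$ preserves the ideal generated by the components of $\tilde v$, and hence its radical, the maximal ideal.

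Consider the connected algebraic group of $n$-jets of pairs consisting of a unit and a coordinate change that fixes the origin and preserves $z=0$. It acts on $n$-jets of vector fields vanishing at the origin. We have just seen that the derivative along $D$ of the $n$-jet of $\tilde v$, written in the coordinates $(s-s_q,z)$, is tangent to its orbit. Take the closure of the union of the orbits of all jets occurring in our family. By \eqref{eConstants} every invariant rational function on it is constant. By Rosenlicht's theorem it has a dense orbit, and this orbit contains the generic jet of the family.

Therefore the derivative of the $n$-jet along any $\partial$ is tangent to the orbit. For each $n$ the elements of the Lie algebra that realize this derivative form a nonempty affine space of finite dimension. The inverse limit of these spaces is nonempty. This gives a formal lift $\partial+\zeta$ with $\zeta\in T\otimes\sO_q$, and $v\wedge\zeta$ is the solution.
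\end{proof}

\section{Centers in Characteristic $p$}\label{sCharP}

In characteristic $p$ the power $v^p$ is a vector field of degree at most $2p+1$ that commutes with $v$. Hence
\[
 \Delta=v\wedge v^p\qquad\text{satisfies}\qquad L(\Delta)=0,\quad\deg\Delta\le2p+4 .
\]

\begin{thm}\label{tCharP}
Let $R$ be a domain of characteristic $0$ and $v$ a cubic system \eqref{eSystem} over $R$ all of whose focal values vanish. Let $R\to\kappa$ be a homomorphism to a field of characteristic $p\ge29$. Then over $\kappa$ either $\Delta=0$, or $v$ has a polynomial inverse integrating factor of degree at most $p+4$.
\end{thm}

The conclusion is not affected by extending $\kappa$. So we may assume that $R$ contains $\ZZ_{(p)}$ and $\sqrt{-1}$ and that the linear part of $v$ is $S=x\partial_x-y\partial_y$. We put $u=xy$ and $J=(x^p,y^p)$. The {\sl weight} of a monomial or a monomial vector field is its eigenvalue under $S$. The {\sl order} of a series is its lowest total degree in $x,y$. The center condition enters through the following local statement.

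\begin{lem}\label{lWronskian}
There are a unit $\epsilon$ and a series $\tilde u=xy+\dots$ in $\kappa[[x,y]]$, and series $a,b\in\kappa[[u]]$, such that
\[
 \Delta\equiv\epsilon\bigl(x^pa(\tilde u)+y^pb(\tilde u)\bigr)\bmod J^2
 \qquad\text{and}\qquad a'b-ab'\equiv0\bmod u^{p-3}.
\]
\end{lem}

\begin{proof}
A formal coordinate change over $R$, tangent to the identity, removes all terms of $v$ whose weight is not divisible by $p$. Since $s_1=0$, the remaining cubic term is a multiple of $uS$, and we remove it by dividing $v$ by a unit in $R[[u]]$. These steps multiply $\Delta$ by a unit and do not change $x^p$ and $y^p$ modulo $(p)+J^2$. So we may assume $v=S+N$, where $N$ has order at least $5$ and all its weights are divisible by $p$.

Put $n=N(u)=S\wedge N$. Over $\kappa$ we have $[S,N]=0$ and $v^p=S+N^p$. As $N^p$ has order greater than $4p$,
\begin{equation}\label{eDeltaN}
 \Delta\equiv-n\bmod J^2 .
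\end{equation}

We now compute in characteristic $0$, with series of homogeneous Laurent polynomials in $x,y$. A subscript $i$ denotes the part of weight $ip$, and a prime denotes $\partial_u$ in the coordinates $(x,u)$. Put $r=N(x)/x$ and $m=n/(1+r)$. Both have coefficients in $R$. Since $n$ and $ur$ are power series, $r_i$ has order at least $|i|(p-2)$, and $m_i$ has order at least $|i|(p-2)+2$.

Let $H=u+\dots$ be a formal first integral over $R\otimes\QQ$. Discarding the other weights and composing with a series in one variable, we may assume $H=\sum H_i$ and $H_0=u$. The equation $v(H)=0$ reads $S(H)+mH'=0$. Its part of weight $0$ is
\[
 m_0=-\sum_{i\ne0}m_{-i}H_i' .
\]
Since $H_i$ has order at least $|i|p$, the right side has order at least $2p-2$, and the terms with $|i|\ge2$ have order at least $4p-6$. The parts of weight $\pm p$ then give $\pm pH_{\pm1}\equiv-m_{\pm1}$ modulo terms of order at least $3p-4$. Together,
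\[
 p\,m_0\equiv m_{-1}m_1'-m_1m_{-1}'
\]
modulo terms of order at least $4p-6$. Write $m_1=x^p\alpha(u)$ and $m_{-1}=y^p\beta(u)$. Since $(y^p)'=py^p/u$, we obtain
\begin{equation}\label{eSecondOrder}
 p\,m_0\equiv u^p(\alpha'\beta-\alpha\beta')-p\,u^{p-1}\alpha\beta\bmod u^{2p-3}.
\end{equation}
This has two consequences. First, $\alpha'\beta-\alpha\beta'\equiv0$ modulo $(p,u^{p-3})$. Second, $m_0\equiv-\alpha(0)\beta(0)u^{p-1}$ modulo $u^p$.

It remains to go back to $n=m(1+r)$. The series $r_1$ has order at least $p$. The coefficient of $y^{p-1}$ in $N(x)$ is $\beta(0)$, so $r_{-1}=\beta(0)y^p/u+\dots$. Therefore
\[
 n_0\equiv m_0+m_1r_{-1}\equiv0\bmod u^p ,
\]
that is, $n_0\in J^2$. Also $n_i\in J^2$ for $|i|\ge2$. Finally $n_1=x^pa(u)$ and $n_{-1}=y^pb(u)$ with $(a,b)\equiv(1+r_0)(\alpha,\beta)$ modulo $u^{p-2}$. The lemma now follows from \eqref{eDeltaN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tCharP}]
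Assume $\Delta\neq0$. By Lemma \ref{lWronskian} we can write
\[
 \Delta=x^pA+y^pB+\Delta_2,
\]
where $\Delta_2\in J^2$, and $A,B$ have degree at most $p+4$ and contain no monomial of $J$. Since $J/J^2$ is free over $\kappa[[x,y]]/J$, we have $A\equiv\epsilon a(\tilde u)$ and $B\equiv\epsilon b(\tilde u)$ modulo $J$. For the same reason $L(\Delta)=0$ implies $L(A),L(B)\in J$.

Some nontrivial combination $c_1a+c_2b$ is divisible by $u^{(p-1)/2}$. Otherwise the span of $a$ and $b$ would have a basis with $u$-adic orders $i<j\le(p-3)/2$, and the Wronskian would have order $i+j-1<p-3$. So $V=c_1A+c_2B$ has only terms of degrees $p-1,\dots,p+4$.

Suppose $V\ne0$. We have $L=S+L_1+L_2$, where $L_j$ raises the degree by $j$ and changes the weight by at most $3j$. A monomial outside $J$ is killed by $S$ only if its weight is $0$. By induction, $L(V)\in J$ implies that all weights in the part of $V$ of degree $p-1+j$ have absolute value at most $3j\le15$. Hence all exponents in $L(V)$ are at most $(p+19)/2+3<p$. So $L(V)\in J$ forces $L(V)=0$.

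Suppose $V=0$, say $A=cB$. With $\ell=cx^p+y^p$ we can then write
\[
 \Delta=\ell B_1+x^{2p}A_1,\qquad \deg B_1\le p+4,\quad\deg A_1\le4 .
\]
From $\ell L(B_1)=-x^{2p}L(A_1)$ we see that $\ell$ divides $L(A_1)$, which has degree at most $6$. Thus $L(A_1)=L(B_1)=0$, and one of $A_1,B_1$ is nonzero.
\end{proof}

We return to $K$ and $U$. All our data are defined over a finitely generated subring of $\CC$. ``For almost all $p$'' means: after reduction at every closed point of a dense open subset of its spectrum. A subspace of $\Der K$ is {\sl $p$-closed} if for almost all $p$ its reduction is closed under $\partial\mapsto\partial^p$.

\begin{prop}\label{pClosed}
The space $U$ of unfolding directions is $p$-closed.
\end{prop}

\begin{proof}
For almost all $p$ the reduction of $v$ is properly cubic over an infinite field $\kappa$, and the reduction of $U$ is its space of unfolding directions. Let $\partial$ be one of them and $h$ a solution of \eqref{eUnfold}. By \eqref{eSequence} there are an affine cover of $\PP^2\setminus Z$ and sections $\zeta_i$ of $T$ with $v\wedge\zeta_i=h$. The derivations $W_i=\partial+\zeta_i$ are lifts of $\partial$. Hence $W_i^p=\partial^p+\zeta_i^*$ is a lift of $\partial^p$, and $\zeta_i^*$ is again a section of $T$. So
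\[
 L(h_i)=C_{\partial^p}\qquad\text{for the local sections } h_i=v\wedge\zeta_i^* \text{ of }\sO(4).
\]

If $\Delta=0$, the multiples of $v$ are closed under $p$-th powers and under brackets with the $W_i$. By Jacobson's formula $W_i^p-W_j^p$ is a multiple of $v$. So the $h_i$ glue, and the resulting section extends over $Z$.

If $\Delta\ne0$, the rational first integrals of $v$ form the field $\kappa(x^p,y^p)$. Let $F$ be the relative Frobenius of $\PP^2$. The map $L\colon F_*\sO(4)\to F_*\sO(6)$ is linear. Its kernel is saturated of rank one, so it is a line bundle $\sO(-e)$. Theorem \ref{tCharP} says that $e\le1$. Choose a line $l$ in the target of $F$ that misses $F(Z)$. The differences $h_i-h_j$ form a cocycle in $\sO(-e)$, and
\[
 H^1\bigl(l,\sO(-e)\bigr)=0 .
\]
After adding local sections of $\ker L$, the $h_i$ therefore glue on the curve $F^{-1}(l)$ of degree $p$. As $H^1(\PP^2,\sO(4-p))=0$, the result is the restriction of a global section $h^*$ of $\sO(4)$. Now $L(h^*)-C_{\partial^p}$ is a section of $\sO(6)$ that vanishes on a curve of degree $p>6$. Hence it is zero.
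\end{proof}

\section{From $p$-th Powers to First Integrals}\label{sArithmetic}

The {\sl $p$-curvature} of an integrable connection is $\psi(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$. It commutes with the connection. We call a connection {\sl finite} if it has a basis of algebraic horizontal sections. We use the following known results.

\begin{thm}\label{tKnown}\
\begin{enumerate}
\item An integrable connection on a complex variety whose $p$-curvature vanishes for almost all $p$ is finite in each of two cases: its differential Galois group is solvable \cite[4.3.6, 7.1.3]{Andre}, or it is irreducible of rank $2$ on $\PP^1\setminus\{0,1,\infty\}$. In the second case it is regular singular by \cite{Katz70}, hence a twisted hypergeometric equation, and \cite[\S6]{Katz72} applies.
\item Let $G$ be an algebraic group over a number field. A Lie subalgebra of $\Lie G$ that is closed under $p$-th powers for almost all $p$ is the Lie algebra of an algebraic subgroup \cite[Theorem 2.3]{Bost}.
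\item For an abelian scheme over an irreducible scheme $B$ of finite type over $\sO_{\CC_l}$, the points of $B(\sO_{\CC_l})$ at which the endomorphism ring is larger than the geometric generic one are nowhere dense in the $l$-adic topology \cite[Proposition 1.13]{MaulikPoonen}.
\end{enumerate}
\end{thm}

\begin{lem}\label{lClosedForm}
Let $K'$ be a function field over $\CC$ and $U'\subset\Der K'$ a $p$-closed subspace. If a nonzero closed rational $1$-form vanishes on $U'$, then $U'$ kills a nonconstant element of $K'$.
\end{lem}

\begin{proof}
Every closed rational $1$-form is the pull-back of an invariant form under a rational map $a$ to a connected commutative algebraic group $G$, a generalized Albanese variety \cite{FW}. Among all nonzero closed forms vanishing on $U'$, choose one for which $\dim G$ is minimal. Then the image of $a$ lies in no coset of a proper subgroup, so $a^*$ is injective on invariant forms.

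Let $\fh\subsetneq\Lie G$ be the common kernel of the invariant forms $\phi$ with $a^*\phi|_{U'}=0$. The Cartier operator $C$ commutes with pull-back and satisfies
\[
 (C\phi)(\partial)^p=\phi(\partial^p)-\partial^{p-1}\bigl(\phi(\partial)\bigr).
\]
So it preserves the reduction of this space of forms, and $\fh$ is closed under $p$-th powers for almost all $p$. It suffices to show that $\fh=\Lie G'$ for an algebraic subgroup $G'$, because $U'$ then kills the pull-backs of functions on $G/G'$.

Suppose that $G$ has a subgroup $N$ isomorphic to $\GG_a$ or $\GG_m$. By minimality $\fh\oplus\Lie N=\Lie G$. So $\fh$ is an integrable connection on the $N$-torsor $G\to G/N$ with vanishing $p$-curvature. By Theorem \ref{tKnown}(1) its leaf through the identity is algebraic.

Otherwise $G$ is an abelian variety. Spread out $G$, $\fh$ and $\End G$ over a variety $B$ defined over $\overline\QQ$, which we shrink as needed. By Theorem \ref{tKnown}(2), each $\fh_b$ with $b\in B(\overline\QQ)$ is the Lie algebra of an abelian subvariety. If $\End G_b=\End G$, then $\fh_b=e_b\Lie G_b$ for an idempotent $e_b\in\End G\otimes\QQ$. The subspaces
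\[
 I_b=\{e\in\End G\otimes\overline\QQ:\ e\Lie G_b\subset\fh_b\}
\]
define a morphism from $B$ to a Grassmannian. For $b$ as above, $I_b$ is the right ideal generated by $e_b$ and by the annihilator of $\Lie G_b$, and this annihilator does not depend on $b$. So all these $I_b$ are defined over one number field. By Theorem \ref{tKnown}(3) and continuity, the morphism takes values in a fixed finite extension of $\QQ_l$ on a nonempty open subset of $B(\CC_l)$. It is therefore constant. Hence $\fh=e_b\Lie G$ for any such $b$, and $\fh$ is algebraic.
\end{proof}

\begin{prop}\label{pRigid}
Let $K$ and $U$ be as in Section \ref{sFlow}.
\begin{enumerate}
\item A closed $1$-form over a finite extension of $K$ that vanishes on $U$ is zero.
\item An integrable connection of rank one over $K$ whose $p$-curvature vanishes on $U$ for almost all $p$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
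Part (1) follows from Proposition \ref{pClosed}, Lemma \ref{lClosedForm} and \eqref{eConstants}.

For (2) write the connection as $d-\phi$. The derivations $\partial+\phi(\partial)w\partial_w$ of $K(w)$ with $\partial\in U$ span a $p$-closed subspace on which $dw/w-\phi$ vanishes. By Lemma \ref{lClosedForm} they have a nonconstant first integral. Each term $bw^n$ of its Laurent expansion is a first integral too, and by \eqref{eConstants} there is a nonzero term with $n\neq0$. Then $n\phi+db/b$ vanishes on $U$, so it is zero by (1).
\end{proof}

\section{Unfoldings Along the Line at Infinity}\label{sInfinity}

In this section we prove the following statement and deduce Theorem \ref{tMain}.

\begin{thm}\label{tClosure}
We have $U=\Der K$.
\end{thm}

We begin with the cubic part of $v$. The corresponding part $\omega_3$ of $\omega$ satisfies
\[
 \frac{\omega_3}{f_4}=\frac{dx}{x}-\rho(s)\,ds .
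\]
The poles of $\rho\,ds$ on $\lineinfty$ are bounded by the divisor of $f_4$. For a homogeneous function $g$ of degree $0$, the derivation $\partial+gE$ normalizes $v_3$ exactly if $dg/ds=\partial\rho$. By Lemma \ref{lLocal} this equation is solvable at each $q\in\Sigma$. Hence the residues of $\rho\,ds$ lie in $\CC$.

A linear coordinate change over $K$ and a rescaling of $v$ affect neither $U$ nor Lemma \ref{lLocal}, and in the proof of Theorem \ref{tClosure} we no longer need the form of $v_1$. So we may assume that $f_4(1,s)$ is monic and that $\rho$ is as in Table \ref{tForms}, with $\lambda_i\in\CC$ and $\tau\in K$. Then $v_3$ is defined over $\CC(\tau)$. We allow $\tau\in\CC$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$\Sigma$ & multiplicities in $f_4$ & $\rho$\\ \hline
$\infty,0,1,\tau$ & $1,1,1,1$ & $\lambda_0/s+\lambda_1/(s-1)+\lambda_2/(s-\tau)$\\
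$\infty,0,1$ & $2,1,1$ & $\lambda_0/s+\lambda_1/(s-1)+\tau$\\
$\infty,0$ & $2,2$ & $\lambda_0/s+\lambda_1/s^2+\tau$\\
$\infty,0$ & $3,1$ & $\lambda_0/s+\lambda_1s+\tau$\\
$\infty$ & $4$ & $\lambda_1s+\lambda_2s^2+\tau$\\ \hline
\end{tabular}
\medskip
\caption{Normal forms for the cubic part.}\label{tForms}
\end{table}

Let $A_n$ be the part of degree $n$ of $K[x,y,1/f_4]$ and $\hat A=\prod_{n\le0}A_n$. For $q\in\Sigma$ put $A_{q,n}=z^{-n}K((s-s_q))$ and $\hat A_q=\prod_{n\le0}A_{q,n}$. The ring $\hat A_q$ contains $\hat A$ and $\sO_q$. We try to glue the local solutions of Lemma \ref{lLocal}, one degree at a time.

\begin{defn}
For $k\ge0$ let $\fg_k$ be the $K$-vector space of tuples
\[
 W=\bigl(\partial+gE,\ (\partial+g_qE)_{q\in\Sigma}\bigr),\qquad \partial\in\Der K,\quad g\in\hat A,\quad g_q\in\hat A_q,
\]
such that $fg_q\in z^{-4}\sO_q$, $\ L(fg_q)=C_\partial$ and $g_q-g\in z^k\hat A_q$ for all $q$.
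\end{defn}

Every $\partial\in U$ comes from an element of every $\fg_k$, namely the one with $g=g_q=h/f$. The map $\fg_0\to\Der K$ is surjective by Lemma \ref{lLocal}. The obstructions to going further lie in
\[
 H_k=\ker\bigl(v_3\colon B_{-k}\to B_{2-k}\bigr),\qquad\text{where}\quad B_n=\Bigl(\bigoplus_{q\in\Sigma}A_{q,n}\Bigr)\Big/A_n .
\]
For $W\in\fg_k$ let $\theta(W)\in B_{-k}$ be the class of the parts of degree $-k$ of the $g_q-g$. Let $g_0$ be the part of degree $0$ of $g$, and let $\nabla_W=\partial-kg_0$ be the action of $\partial+g_0E$ on $B_{-k}$.

\begin{lem}\label{lCocycle}
The space $\fg_k$ is a Lie algebra under the componentwise bracket. It acts on $H_k$ by $\nabla$, the map $\theta$ takes values in $H_k$, and
\begin{equation}\label{eCocycle}
 \theta([W,W'])=\nabla_W\theta(W')-\nabla_{W'}\theta(W).
\end{equation}
If $\theta(W)=0$, then the derivation $\partial$ underlying $W$ comes from $\fg_{k+1}$.
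\end{lem}

\begin{proof}
The bracket of two local components is a lift. To see that its solution of \eqref{eUnfold} lies in $z^{-4}\sO_q$, it is enough to localize at the primes of height one of $\sO_q$. There \eqref{eSequence} allows us to make both lifts regular by adding multiples of $v$. This changes the bracket only by a multiple of $v$.

For $a,a'\in z^k\hat A_q$ we have
\[
 [\partial+gE,\,a'E]\equiv(\partial a'-kg_0a')E,\qquad [aE,a'E]\equiv0\qquad\bmod z^{k+1}\hat A_qE .
\]
So $\fg_k$ is closed under brackets and \eqref{eCocycle} holds.

If $a\in A_{q,-k}$, the part of degree $6-k$ of $L(fa)$ is $f_4v_3(a)$. Since $L(f(g_q-g))=C_\partial-L(fg)$ is independent of $q$ and has its homogeneous parts in $K[x,y,1/f_4]$, we get $\theta(W)\in H_k$. For $k\ge1$ the derivation $\partial+g_0E$ is the leading part of a lift. It therefore normalizes $v_3$ and preserves $H_k$. For $k=0$ we have $H_0=K^\Sigma/K$, because a rational form on a line without residues is exact, and $\nabla_W=\partial$. For the last claim, change $g$ by an element of $A_{-k}$.
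\end{proof}

We call a $\fg_k$-module {\sl scalar} if it has a $K$-basis in which all connection matrices are scalar. This property passes to subquotients when $\fg_k\to\Der K$ is surjective.

\begin{lem}\label{lTypes}
Either $H_k$ is scalar, or $\dim H_k=2$ and $\tau\notin\CC$. In the second case there is a basis in which the trace-free part of $\nabla$ is pulled back by $\tau$ from a connection $\nabla^0$ on $\PP^1\setminus\{0,1,\infty\}$.
\end{lem}

\begin{proof}
We may assume $k\ge1$. If $v_3$ kills some $0\ne\varphi\in A_{-k}$, then as for $k=0$ we find $H_k=(K^\Sigma/K)\varphi$. Since $\nabla_W\varphi\in K\varphi$, this module is scalar.

Otherwise consider the rank one connection $d+k\rho\,ds$ on $\lineinfty\setminus\Sigma$. It has no horizontal section, and its pole orders add up to at most $4$. So its first de Rham cohomology has dimension at most $2$. The residue pairing identifies $H_k$ with the dual of this cohomology.

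Choose a rational function $g^0(s,\tau)$ with $dg^0/ds=\partial_\tau\rho$. It is $-\lambda_2/(s-\tau)$ in the first row of Table \ref{tForms} and $s$ in the other rows. Then
\begin{equation}\label{eC}
 g_0=\partial(\tau)\,g^0+c(W)\qquad\text{with } c(W)\in K .
\end{equation}
So $\nabla_W$ differs by the scalar $-kc(W)$ from the dual Gauss--Manin connection with respect to $\tau$. This has no singularities outside $\tau=0,1,\infty$, because for the other values the poles are distinct and have constant orders. If $\tau\in\CC$ or $\dim H_k\le1$, the module is scalar.
\end{proof}

\begin{prop}\label{pInduction}
The map $\fg_k\to\Der K$ is surjective for all $k$.
\end{prop}

\begin{proof}
Assume this for $k$ and let $\fa$ be the kernel. Define $c(W)$ by \eqref{eC} if $k\ge1$, and put $c=0$ if $k=0$. An element $W\in\fa$ acts on $H_k$ by $-kc(W)$. For $W\in\fa$ and $W'\in\fg_k$ over $\partial'$ we have $c([W',W])=\partial'c(W)$. So $\fa^0=\fa\cap\ker c$ is an ideal, and by \eqref{eCocycle} its image under $\theta$ is a submodule. From now on we regard $\theta$ as a map to
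\[
 \bar H=H_k/\theta(\fa^0).
\]
We must find, over each $\partial\in\Der K$, an element $W$ with $\theta(W)=0$. This is possible for $\partial\in U$.

\medskip
{\sl Case 1: $\fa\ne\fa^0$.} Choose $W_1\in\fa$ with $c(W_1)=1$ and put $\alpha=\theta(W_1)$. Since $[W,W_1]\in\fa^0$, equation \eqref{eCocycle} gives
\[
 k\,\theta(W)=-\nabla_W\alpha\qquad\text{for all } W\in\fg_k .
\]
We may change $W$ by multiples of $W_1$. So we need $\nabla_W\alpha\in K\alpha$ for all $W$, and we know this for $W$ over $U$. We may assume $\alpha\ne0$. If $\bar H$ is scalar, the ratios of the coordinates of $\alpha$ are killed by $D$. They are constant by \eqref{eConstants}, and we are done.

Otherwise $\bar H=H_k$ is as in the second case of Lemma \ref{lTypes}. Let $r\in K$ be the ratio of the two coordinates of $\alpha$. Our condition is
\begin{equation}\label{eRiccati}
 \partial r=R(\tau,r)\,\partial\tau,
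\end{equation}
where $dr/d\tau=R(\tau,r)$ is the Riccati equation of $\nabla^0$. Suppose that $r$ is transcendental over $\CC(\tau)$. The derivation $D_1=D/D(\tau)\in U$ restricts to $\partial_\tau+R\,\partial_r$ on $\CC(\tau,r)$. For almost all $p$ we have $D_1^p\in U$ and $D_1^p\tau=0$, so $D_1^pr=0$ by \eqref{eRiccati}. Hence the $p$-curvature of $\nabla^0$ vanishes, and $\nabla^0$ is finite by Theorem \ref{tKnown}(1). The Riccati equation then has a rational first integral, which contradicts \eqref{eConstants}. So $r$ is algebraic over $\CC(\tau)$, and \eqref{eRiccati} for $D$ implies \eqref{eRiccati} for all $\partial$.

\medskip
{\sl Case 2: $\fa=\fa^0$.} Now $\nabla$ is an integrable connection on $\bar H$, and $\theta$ is a closed $\bar H$-valued $1$-form that vanishes on $U$. We have to show $\theta=0$. Let $H'$ be the smallest subconnection that contains the values of $\theta$. For $\partial\in U$ we have $\nabla_\partial\theta(\partial')=\theta([\partial,\partial'])$. Since $\partial^p\in U$ as well,
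\[
 \nabla_\partial^p\,\theta(\partial')=\theta([\partial^p,\partial'])=\nabla_{\partial^p}\theta(\partial')
\]
for almost all $p$. Thus the $p$-curvature of $H'$ vanishes on $U$. By Proposition \ref{pRigid}(2), $\det H'$ is finite.

If $H'$ is scalar, it follows that $H'$ is finite. Otherwise $H'=H_k$ is as in the second case of Lemma \ref{lTypes}. Since $D\tau\neq0$, the $p$-curvature of $\nabla^0$ vanishes. So $\nabla^0$ is finite, and again $H'$ is finite. Over a finite extension of $K$ we can now write $\theta$ in a horizontal basis. Its coordinates are closed $1$-forms that vanish on $U$. They are zero by Proposition \ref{pRigid}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tClosure}]
Given $\partial$, choose $W\in\fg_7$ over it. The homogeneous parts of $fg$ of degrees $4,\dots,-2$ agree with those of $fg_q$. So they have no pole at any $q\in\Sigma$. Hence they are polynomials, and those of negative degree vanish. Let $h$ be their sum. Then $h-fg_q$ has only terms of degree at most $-3$. So the polynomial $L(h)-C_\partial$ has only terms of negative degree, and it is zero.
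\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
One direction is Lemma \ref{lEasy}. Let $v^0$ have a center. If $D$ vanishes at $v^0$, then $L(h_D)=0$ and $\omega-h_D\,dt$ is the unfolding. Otherwise consider $M_0$, in the original coordinates. Its singular locus is invariant under the flow of $D$, so $v^0$ is a smooth point.

View $L$ on polynomials of degree at most $4$ as a matrix of functions on $M_0$, and let $\delta$ be a nonzero minor of maximal size. It vanishes to some finite order $\nu$ at $v^0$ along the trajectory of $D$. Truncate the Taylor series of the trajectory in \'etale coordinates on $M_0$. This gives a smooth algebraic curve $\Lambda\subset M_0$ through $v^0$, with a local parameter $t$, that agrees with the trajectory modulo $t^{\nu+2}$. On $\Lambda$ the minor $\delta$ has order $\nu$, and
\[
 C_{\partial_t}-L(h_D)=O(t^{\nu+1}).
\]
By Theorem \ref{tClosure}, equation \eqref{eUnfold} is solvable for every tangent vector at every smooth point of $M_0$ where $\delta\ne0$. So the left side lies in the image of $L$ over $\CC(\Lambda)$. By Cramer's rule it equals $L(h^*)$ with $h^*=O(t)$. After shrinking $\Lambda$, the form $\omega_t-(h_D+h^*)\,dt$ is the required unfolding. If $v^0$ is real, every step is defined over the reals.
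\end{proof}

\section{Darboux Integrability and Reversibility}\label{sZoladek}

\begin{defn}
The foliation given by a rational form $\omega$ is {\sl transversely projective} if there are rational $1$-forms $\omega_1,\omega_2$ with
\[
 d\omega=\omega\wedge\omega_1,\qquad d\omega_1=\omega\wedge\omega_2,\qquad d\omega_2=\omega_1\wedge\omega_2 .
\]
It is {\sl Darboux integrable} if one can take $\omega_2=0$. In the plane this means that it has an integrating factor $e^{R}\prod C_i^{\alpha_i}$ with $R$ rational and $C_i$ polynomial.

A real center is {\sl reversible} if $\omega$ is proportional to the pull-back of a rational $1$-form under a dominant rational map $\Phi$ to a surface, and $\Phi\circ\sigma=\Phi$ for a germ of a real analytic reflection $\sigma$ at the origin. The fixed curve of $\sigma$ is the {\sl axis}.
\end{defn}

This notion of reversibility is slightly wider than the one in \cite{Zol1}, where $\Phi$ itself has to be a fold at the origin.

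Let $v$ be real and properly cubic with a center. Let $\sG$ be the foliation of $Y=\PP^2\times\Lambda$ constructed in Section \ref{sInfinity}, and $X$ the fiber over $t_0$. We shrink $\Lambda$ so that all fibers are properly cubic. The poles of a transversely affine or projective structure lie on invariant divisors \cite{LPT16}, and $X$ is not invariant. So $v$ inherits such a structure from $\sG$.

\begin{prop}\label{pPullBack}
If $\sG$ is the rational pull-back of a foliation of a surface, then $v$ is Darboux integrable, or it is reversible with a straight line as axis.
\end{prop}

\begin{proof}
Write $\sG=\Phi^*\sH$, where $\sH$ is a foliation with reduced singularities on a smooth projective surface. We may assume that neither $\sG$ nor $v$ has a rational first integral. The fibers of $\Phi$ define a foliation by algebraic curves $\sK\subset\sG$. It is real, since otherwise $\sK$ and its conjugate would sweep out algebraic leaves of $\sG$. It is not tangent to $X$, since otherwise all integral curves of $v$ would be algebraic. So $\Phi|_X$ is dominant and pulls $\sH$ back to the foliation of $v$.

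Let $R$ be the divisor of zeros of $dt$ on $T_\sK$, and $r$ its degree on the fibers. At $o=(0,0,t_0)$ the leaf of $\sG$ is tangent to $X$. Hence $o\in R$ and $r\ge1$. On a general fiber $T_\sK$ has degree $-r$ and $T_\sG$ has degree $-2$. So $T_\sG/T_\sK$ has degree $r-2$.

The differential of $\Phi$ gives a nonzero map $T_\sG/T_\sK\to\Phi^*T_\sH$. It has no polar divisor. Indeed, such a divisor would be contracted to a singular point of $\sH$. A local generator of $\sH$ would strictly increase the associated divisorial valuation, so its linear part would be nilpotent, which is impossible at a reduced singularity. For a general line $\Gamma$ in a general fiber we conclude
\[
 K_\sH\cdot\Phi_*\Gamma\le2-r .
\]

Suppose $r\ge2$. By Miyaoka's theorem $K_\sH$ is pseudoeffective. The class $\Phi_*\Gamma$ is nef and big, so by the Hodge index theorem the nef part of $K_\sH$ is numerically trivial. By McQuillan's classification \cite[Chapters 8, 9]{Brunella}, $\sH$ is given by a closed rational form on a finite cover. Then $v$ has an algebraic integrating factor and is Darboux integrable.

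Suppose $r=1$, so that $R\cap X$ is a line. Let $w$ generate $\sK$ at $o$. We have $\omega(w)=h\,w(t)$, and on $X$ the right side vanishes to order exactly one at $o$. Hence $w(o)\neq0$. Choose a real local first integral $H$ of $\sG$ with $dH(o)\ne0$, and a real first integral $H_1$ of $\sK$ with $dH\wedge dH_1(o)\ne0$. On $X$ the function $H$ has a definite Morse point and $H_1$ is a submersion. So $(H,H_1)|_X$ is a fold along the line $R\cap X$. Let $\sigma$ be the reflection that exchanges its two sheets. Locally $\Phi$ is a function of $(H,H_1)$, so $\Phi|_X\circ\sigma=\Phi|_X$.
\end{proof}

For the unconditional statement we use a theorem of Loray, Pereira and Touzet \cite{LPT20}. Let $\sG$ be a codimension one foliation of a projective manifold. On a component of the space of morphisms from $\PP^1$ that contains a free morphism, the deformations along $\sG$ define the {\sl tangential foliation}. Its tangent space at a general morphism $\gamma$ is $H^0(\gamma^*T_\sG)$. The theorem says that $\sG$ is transversely projective if the general leaf of the tangential foliation is not algebraic.

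\begin{proof}[Proof of Theorem \ref{tZoladek}]
We may assume that $v$ is properly cubic. Under assumption (1) the claim follows from Theorem \ref{tMain} and Proposition \ref{pPullBack}.

Assume (2), and let $q$ be the singular point. It is not the origin. By Proposition \ref{pD} the flow of $D$ lifts to a neighborhood of $q$, so it preserves the analytic type of this singularity. Having a singular point with scalar linear part is a closed condition. It therefore holds on all of $M_0$, and in particular on $\Lambda$.

After a finite base change these points form a section, which we blow up. We then pass to a smooth projective model. On a general fiber the canonical class of the foliation drops by at least the exceptional curve. Let $\gamma$ be the strict transform of a general line through the blown up point. It is a free rational curve, and $\gamma^*T_\sG$ has rank $2$ and degree at least $-1$. So $H^0(\gamma^*T_\sG)\neq0$, and the tangential foliation has leaves of positive dimension.

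If its general leaf is not algebraic, $\sG$ is transversely projective after the base change, and so $v$ is transversely projective. Otherwise evaluation at a general point of $\PP^1$ gives an algebraic curve tangent to $\sG$ through a general point of $Y$. Then $\sG$ is a pull-back from a variety of dimension at most $2$, and Proposition \ref{pPullBack} applies.
\end{proof}

\begin{rem}\label{rGap}
By \cite{LPT16}, a transversely projective foliation is given by a closed rational form on a finite cover, or is pulled back from a Riccati foliation of a ruled surface, or is pulled back from a Riccati foliation over a polydisk Shimura orbifold. For our $\sG$ the first case makes $v$ Darboux integrable, and the second is covered by Proposition \ref{pPullBack}. A real cubic center that is neither Darboux integrable nor reversible must therefore come from a Shimura orbifold, or give a counterexample to the Cerveau--Lins Neto conjecture. We have not excluded these two possibilities.
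\end{rem}

\end{document}
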